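\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
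\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}

\title{Dihedral Extensions of Totally Real Fields\\ with One New Ramified Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}\label{intro}
Let $\T$ be the Hecke algebra of $S_2(\Gamma_0(N))$ for a prime $N$, and let $\T^{\an}$ be the subalgebra generated by the $T_n$ with $(n,2N)=1$. Taylor \cite[Theorem 1.1]{Taylor} proved that $[\T:\T^{\an}]=2^c$, where $c$ is the dimension of the space of Katz cusp forms of weight $1$ and level $\Gamma_0(N)$ over $\F_2$. For $N\equiv3\bmod4$ he determined exactly when $c>0$, and for $N\equiv1\bmod4$ he asked how often this happens. In the second case the expected main source of forms is totally real dihedral fields ramified only at $N$.

Dihedral fields are easy to write down. The difficulty is to make only one prime ramify, since this asks for primes in a thin sequence. We solve this problem over every totally real field over which the dihedral group has its reflection representation, and we allow arbitrary local conditions at finitely many primes. Write $D_m$ for the dihedral group of order $2m$, and $G_F$ for the absolute Galois group of $F$.

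\begin{thm}\label{mainthm}
Let $m\ge3$ be odd and let $F$ be a totally real field containing $\cos(2\pi/m)$. Let $S$ be a finite set of finite places of $F$, and for $v\in S$ let $\varphi_v:G_{F_v}\to D_m$ be any continuous homomorphism. Then for infinitely many primes $\fp$ of $F$ there is a continuous surjection $\varphi:G_F\to D_m$ which is trivial at the real places, is conjugate to $\varphi_v$ at each $v\in S$, is unramified outside $S\cup\{\fp\}$, and has inertia of order $2$ at $\fp$.
\end{thm}

For $m=3$ there is no condition on the totally real field $F$. We deduce Theorem \ref{mainthm} from a Diophantine statement which holds for all totally real $F$ and all odd $m\ge 3$. We write $0\ll\xi\ll1$ if $\xi$ and $1-\xi$ are totally positive.

\begin{thm}\label{approx}
Let $F$ be a totally real field and let $m\ge3$ be odd. Let $S$ be a finite set of finite places, and for $v\in S$ let $U_v\subseteq F_v$ be open and nonempty. Then for infinitely many primes $\fp\notin S$ there is a $\xi\in F$ such that
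\begin{enumerate}[(a),noitemsep]
\item $0\ll\xi\ll1$, and $\xi\in U_v$ for all $v\in S$;
\item $\fp$ is the only prime outside $S$ at which $\xi(1-\xi)$ has odd valuation;
\item for every prime $\fl\notin S$, either $\ord_\fl\xi\ge0$ or $\ord_\fl\xi=-m$.
\end{enumerate}
\end{thm}

Up to $S$-units and ideal classes, this is weak approximation for the equation $x^2+\pi z^2=y^m$ with $\pi$ prime. It has the following consequences.

\begin{cor}\label{cors}\leavevmode
\begin{enumerate}[(1)]
\item Every totally real field has infinitely many totally real cubic extensions whose relative discriminant is a prime ideal.
\item For every totally real field $F$ and every odd $m\ge3$, infinitely many CM quadratic extensions of $F$ have prime relative discriminant and an ideal class of order $m$.
\item For every $n\ge1$, the $n$-fold wreath product $S_3\wr\cdots\wr S_3$ is the Galois group of a totally real extension of $\Q$ ramified at exactly $n$ primes.
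\item There are infinitely many primes $N\equiv1\bmod4$ with $\T^{\an}\ne\T$. One may require that level $N$ carries a weight $1$ Katz eigenform mod $2$ with any prescribed eigenvalues in $\F_2$ at a given finite set of odd primes.
\end{enumerate}
\end{cor}

Part (3) is the minimal ramification conjecture of Boston and Markin \cite{BM} for these groups. Although it is a statement about $\Q$, its proof uses Theorem \ref{mainthm} over fields of unbounded degree. Part (4) falls short of the positive proportion asked for in \cite[Question 5.2]{Taylor}, and we prove nothing about the levels with $\T^{\an}=\T$.

The closest earlier results concern $F=\Q$ and are either conditional or allow several primes. Belabas and Fouvry \cite{BF} used a sieve to find cubic fields whose discriminants have at most seven prime factors, and Taniguchi and Thorne \cite{TT} reduced this to three. Plans \cite{Plans} obtained minimally ramified dihedral extensions of $\Q$ from Schinzel's hypothesis. Merikoski \cite{Mer} found primes of the form $ax^2+by^3$ assuming a conjecture on Hecke eigenvalues. The recent theorem of Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} on primes $n^2+h$ needs a set of shifts $h$ much denser than the cubes.

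We use no sieve. A divisor sum $\sigma(n)$ is divisible by $2$ once for each prime dividing $n$ to an odd power, so a convolution of divisor sums which is nonzero mod $4$ can detect a prime times a square. This device goes back to Bouniakowsky and Liouville; see \cite{Dickson}. Our convolutions are Fourier coefficients of a Hilbert cusp form, and the problem is to find a coefficient which is nonzero mod $4$ at an $m$th power. We arrange that every mod $2$ Galois representation in the form has large image, by means of a good dihedral prime in the sense of Khare and Wintenberger \cite{KW}. We then show that the traces of $m$th powers generate the Hecke algebra. In a related spirit, Wiles \cite{Wiles} used Galois representations to find imaginary quadratic fields with local conditions and class number prime to a given prime.

Section \ref{prelims} fixes notation for Fourier coefficients and proves the statement about traces of $m$th powers. Section \ref{form} constructs the cusp form, and section \ref{proof} proves Theorem \ref{approx}. Theorem \ref{mainthm} and Corollary \ref{cors} are deduced in section \ref{applications}.

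\section{Preliminaries}\label{prelims}
\subsection{Fourier coefficients}\label{fourier}
We use the standard theory of Whittaker and Kirillov models \cite{JL}. Let $F$ be totally real, with finite adeles $\A_f$ and standard additive character $\psi$. Let $M_k$ be the space of holomorphic Hilbert modular forms of parallel weight $k$ and all levels. We view these as functions $f(z,g)$ with $g\in\GL_2(\A_f)$, normalized so that central characters have finite order. Define the coefficient function $W_f$ on $\A_f^\times$ by
\[f\bigl(z,\sm a001\bigr)=c_f(a)+|a|^{k/2}\sum_{\xi\gg0}W_f(\xi a)e^{2\pi i\Tr(\xi z)}.\]
Multiplication of forms is $\GL_2(\A_f)$-equivariant. If $W_f(a)=W_{f'}(a)=0$, then the constant terms do not contribute to $W_{ff'}(a)$, and
\begin{equation}\label{product}
W_{ff'}(a)=\sum_{0\ll\xi\ll1}W_f(\xi a)\,W_{f'}((1-\xi)a).
\end{equation}

Let $\chi$ be a Hecke character with $\chi^2=1$ which is trivial at the real places. For a finite place $v$, let $I_v$ be the space of locally constant functions on $\GL_2(F_v)$ satisfying
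\[\phi\bigl(\sm a*0dg\bigr)=\chi_v(d)\,|a/d|^2\phi(g).\]
This is an irreducible principal series. The holomorphic Eisenstein series of weight $4$, which converge absolutely, give an equivariant map $E:\bigotimes'_vI_v\to M_4$. Up to a nonzero constant, the coefficient function of $E(\otimes\phi_v)$ is the product of the local functions
\begin{equation}\label{jacquet}
W_{\phi_v}(a)=\chi_v(a)|a|^{-3}\int_{F_v}\phi_v\bigl(\sm0{-1}1x\bigr)\psi_v(-ax)\,dx.
\end{equation}
We need two facts about these functions. First, every locally constant compactly supported function on $F_v^\times$ is of the form $W_{\phi_v}$. Second, if $\chi$ and $\psi$ are unramified at $\fl$ and $\phi_\fl$ is spherical, then $W_{\phi_\fl}(a)$ is proportional to $\sigma_\fl(\ord_\fl a)$, where
\[\sigma_\fl(n)=\sum_{j=0}^n\bigl(\chi(\fl)\Nm\fl^3\bigr)^j\quad(n\ge0),\qquad\sigma_\fl(n)=0\quad(n<0).\]
For $\fl\nmid2$ we have
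\begin{equation}\label{parity}
\sigma_\fl(n)\text{ is odd}\iff n\text{ is even and nonnegative}.
\end{equation}

\subsection{Traces of $m$th powers}
\begin{lem}\label{powers}
Let $m\ge3$ be odd, $G$ a group, and $R$ a finite-dimensional commutative $\overline{\F}_2$-algebra. Let $t:G\to R$ be a function whose values generate $R$ and which satisfies
\begin{equation}\label{trace}
t(xy)+t(xy^{-1})=t(x)t(y).
\end{equation}
Suppose that the composite of $t$ with each algebra homomorphism $R\to\overline{\F}_2$ is the trace of a representation with image $\SL_2(\F_Q)$, for some power $Q>(m+1)^2$ of $2$. Then the elements $t(g^m)$, $g\in G$, generate $R$ as an $\overline{\F}_2$-algebra.
\end{lem}
\begin{proof}
By Nakayama's lemma, it is enough to show that these elements separate the points of $\operatorname{Spec}R$, and that no nonzero tangent vector kills all of them.

Let $\rho_1,\rho_2$ be the representations at two points, and suppose that $\Tr\rho_1(g^m)=\Tr\rho_2(g^m)$ for all $g$. If $\rho_1(g)=1$, then $\rho_2(g^m)$ has trace $0$, so $\rho_2(g)^{2m}=1$. The group $\rho_2(G)$ is simple and has an element of order greater than $2m$, so its normal subgroup $\rho_2(\ker\rho_1)$ is trivial. By symmetry the kernels agree, and so both images are $\SL_2(\F_Q)$ for the same $Q$. Every automorphism of this group is an inner automorphism composed with a field automorphism. After exchanging $\rho_1$ and $\rho_2$ if necessary, we therefore have $\Tr\rho_2=(\Tr\rho_1)^{2^j}$ with $1\le2^j\le\sqrt Q$. For a generator $\alpha$ of $\F_Q^\times$ this gives $\alpha^{2^jm}=\alpha^{\pm m}$, so $Q-1$ divides $m(2^j\mp1)$. Since $m(\sqrt Q+1)<Q-1$, we get $j=0$, and the two points coincide.

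Now let $\partial:R\to\overline{\F}_2$ be a derivation at a point with representation $\rho$, and suppose that $\partial t(g^m)=0$ for all $g$. Taking $y=1$ in \eqref{trace} gives $t(x)t(1)=0$ for all $x$. The $t(x)$ generate the unit ideal, so $t(1)=0$. Induction using \eqref{trace} now gives $t(g^m)=P_m(t(g))$, where $P_m(z+z^{-1})=z^m+z^{-m}$. We have
\[P_m'(z+z^{-1})=m\,(z^{m-1}+z^{m-3}+\dots+z^{1-m}).\]
Call $g$ \emph{bad} if $\Tr\rho(g)=z+z^{-1}$ with $z^m=1$ and $z\ne1$. As $m$ is odd, $\partial t(g)=0$ unless $g$ is bad.

There are $(m-1)/2$ bad traces, and each trace is taken by at most $Q(Q+1)$ of the $Q(Q^2-1)$ elements of $\SL_2(\F_Q)$. Since $3(m-1)/2+1<Q-1$, for any $x\in G$ we can find $y$ such that $\Tr\rho(y)\ne0$ and none of $y,xy,xy^{-1}$ is bad. Applying $\partial$ to \eqref{trace} gives $\Tr\rho(y)\cdot\partial t(x)=0$. Hence $\partial$ kills every $t(x)$, and $\partial=0$.
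\end{proof}

\section{A cusp form that counts solutions}\label{form}
Let $F,m,S,U_v$ be as in Theorem \ref{approx}, and put $U=\prod_{v\in S}U_v$. We may shrink $U$. We may also add a prime $v$ to $S$, provided we choose $U_v$ to consist of integral elements $\xi$ with $\ord_v(\xi(1-\xi))$ even. Adding primes excludes any finite set of candidates for $\fp$, so it is enough to find one $\xi$. We assume that $S$ contains the primes dividing $2$ and the different of $F$, and that each $U_v$ is a compact open subset of $F_v\smallsetminus\{0,1\}$.

\subsection{A solution with arbitrary denominator}\label{first}
Choose $\xi_v\in U_v$ for each $v\in S$. By weak approximation and the existence of primes in ray classes, there is a totally negative $\alpha\in F$ which lies in $(1-\xi_v^{-1})F_v^{\times2}$ for all $v\in S$ and whose ideal, away from $S$, is a single prime $\fp_0$. Choose $y\in F$ which is a unit at $\fp_0$ and makes $\alpha y^2$ close to $1-\xi_v^{-1}$ for all $v\in S$. Put
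\[\xi_0=\frac1{1-\alpha y^2},\qquad\text{so that}\qquad\xi_0(1-\xi_0)=-\alpha y^2\xi_0^2.\]
Then $\xi_0$ satisfies (a) and (b), with $\ord_{\fp_0}\xi_0=0$ and $\ord_{\fp_0}(1-\xi_0)=1$. Let $\fn_0$ be the prime-to-$S$ part of its denominator. We can write $\xi_0=(u_0+2+u_0^{-1})/4$ with $u_0$ of norm $1$ in $K_0=F(\sqrt\alpha)$. There are infinitely many choices of $y$, so we may assume that $u_0$ is not a root of unity.

By weak approximation there is a totally real quadratic extension of $F$ in which $\fp_0$ is inert and the primes dividing $\fn_0$ split. Let $\eta$ be its character. Add the primes at which $\eta$ ramifies to $S$, taking for each new $U_v$ a small compact open neighborhood of $\xi_0$. This is allowed, because the new primes do not divide $\fp_0\fn_0$. The set $S$ is now fixed. Choose $\chi\in\{1,\eta\}$ so that
\begin{equation}\label{two}
\sigma_{\fp_0}(1)=1+\chi(\fp_0)\Nm\fp_0^3\equiv2\pmod4.
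\end{equation}

Finally, shrink $U$ around $\xi_0$ so that the following hold for $\xi\in F\cap U$ with $0\ll\xi\ll1$.
\begin{enumerate}[(U1)]
\item There is a prime $\fl\notin S$ with $\eta(\fl)=-1$ and $\ord_\fl(\xi(1-\xi))$ odd.
\item If $\xi\fn_0$ is integral outside $S$, then $\xi=\xi_0$.
\end{enumerate}
For (U1), reciprocity gives
\[\prod_{\fl\notin S}\eta(\fl)^{\ord_\fl(\xi(1-\xi))}=\prod_{v\in S}\eta_v(\xi(1-\xi)).\]
The left side is $-1$ at $\xi_0$, and the right side is locally constant on $U$. For (U2), the elements in question lie in a compact set of adeles, so there are only finitely many to remove.

\subsection{The auxiliary prime}
Let $L$ be the compositum of the finitely many quadratic extensions of $F$ which are unramified at all finite primes outside $S$. Fix a rational prime $r>(m+1)^2+1$ which is unramified in $K_0L$ and for which $u_0\notin K_0^{\times r}$.

\begin{lem}\label{aux}
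There is a prime $\fq\notin S$, not dividing $\fp_0\fn_0$, which splits completely in $L$ and is inert in $K_0$, such that $q=\Nm\fq$ satisfies $r\mid q+1$ and $u_0^{(q+1)/r}\not\equiv1\bmod\fq$.
\end{lem}
\begin{proof}
Ramification at $\fp_0$ and at $r$ shows that $K_0$, $L$ and $F(\mu_r)$ are linearly disjoint over $F$, and that $[F(\mu_r):F]=r-1$. Their compositum $M$ has degree prime to $r$ over $K_0$, so $u_0$ is not an $r$th power in $M$. Let $w^r=u_0$. The conjugate of $u_0$ is $u_0^{-1}$, so $M(w)/F$ is Galois.

Choose $\gamma\in\Gal(M(w)/F)$ which is trivial on $L$, is nontrivial on $K_0$, and inverts $\mu_r$. Then $\gamma(w)=\zeta w^{-1}$ with $\zeta\in\mu_r$, and after changing $\gamma$ by an element of $\Gal(M(w)/M)$ we have $\zeta\ne1$. By Chebotarev, take $\fq$ of large norm with Frobenius $\gamma$. Then $q\equiv-1\bmod r$, and $u_0^{(q+1)/r}=w^{q+1}\equiv\zeta$ modulo a prime above $\fq$.
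\end{proof}

Let $k$ be the residue field at $\fq$, and let $C$ be the group of elements of norm $1$ in its quadratic extension. By Lemma \ref{aux}, there is a character $\theta:C\to\C^\times$ of order $r$ with $\theta(u_0)\ne1$. Define $\kappa:k\to\Z[\mu_r]$ by
\[\kappa\Bigl(\frac{u+2+u^{-1}}4\Bigr)=\theta(u)+\theta(u)^{-1}-\theta(u)^2-\theta(u)^{-2}\qquad(u\in C),\]
and by $\kappa=0$ on the rest of $k$. Since $\theta$ and $\theta^2$ are nontrivial of odd order,
\begin{equation}\label{kappa}
\kappa(0)=\kappa(1)=0,\qquad\sum_{x\in k}\kappa(x)=\sum_{u\in C}\bigl(\theta(u)-\theta(u)^2\bigr)=0.
\end{equation}
If $\zeta=\theta(u_0)$, then $\kappa(\xi_0)=-\zeta^{-2}(1-\zeta)(1-\zeta^3)$. So $\kappa(\xi_0)$ is a unit at every prime above $2$.

Let $\tau_\theta$ be the cuspidal representation of $\PGL_2(k)$ attached to $\theta$. Its character is $q-1$ at the identity, $-1$ on nontrivial unipotent elements, $0$ on split regular elements, and $-\theta(u)-\theta(u)^{-1}$ on an elliptic element whose eigenvalues have ratio $u$ \cite[\S6]{BH}. The character of $\tau_{\theta^2}$ minus that of $\tau_\theta$ is therefore
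\[X(g)=\kappa\Bigl(\frac{(\Tr g)^2}{4\det g}\Bigr).\]

\subsection{The local weight at $\fq$}
Let $\varpi$ be a uniformizer at $\fq$, and give $\OO_\fq$ volume $1$. Let $V\subset I_\fq$ be the space fixed by the kernel of $\GL_2(\OO_\fq)\to\GL_2(k)$. We identify $V$ with the functions on $\PP^1(k)$ by evaluating at $\sm0{-1}1x$ for $x\in k$, and at the identity for $x=\infty$. Up to an inner automorphism of $\PGL_2(k)$, the action on $V$ is the usual permutation action.

\begin{lem}\label{local}
There is a tensor $\Phi=\sum_i\phi_i\otimes\phi_i'$ in the sum of the $\tau_\theta$- and $\tau_{\theta^2}$-isotypic parts of $V\otimes V$ such that the function
\[\omega(\xi)=\sum_iW_{\phi_i}(\xi/\varpi)\,W_{\phi'_i}((1-\xi)/\varpi),\qquad\xi\in F_\fq\smallsetminus\{0,1\},\]
takes values in $\overline{\Z}[1/q]$, vanishes for $\xi\notin\OO_\fq$, and satisfies $\omega(\xi)\equiv\kappa(\xi)\bmod2$ for $\xi\in\OO_\fq$.
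\end{lem}
\begin{proof}
Apply $\sum_gX(g)g$ to the characteristic function of $(0,\infty)\in\PP^1(k)^2$. The result lies in the required isotypic parts, and it is the function
\[\Phi(x,y)=\sum_{g0=x,\ g\infty=y}X(g).\]
It vanishes if $x=y$. It vanishes if $y=\infty$, since $X$ is zero on triangular matrices. For $x=\infty$ and $y\in k$ it equals $\sum_{s\in k^\times}\kappa(-y^2/4s)$, which is $0$ by \eqref{kappa}. For distinct $x,y\in k$ the matrices are $\sm y{xs}1s$, so
\[\Phi(x,y)=\sum_{s\in k^\times}\kappa\Bigl(\frac{(y+s)^2}{4s(y-x)}\Bigr).\]
If $y=0$, this is again $0$. If $y\ne0$, the terms at $s$ and $y^2/s$ are equal, so only $s=\pm y$ survive mod $2$. Thus $\Phi\equiv\Phi_0\bmod2$, where
\[\Phi_0(x,y)=\kappa\Bigl(\frac y{y-x}\Bigr)\text{ for distinct }x,y\in k,\qquad\Phi_0=0\text{ elsewhere}.\]
By \eqref{kappa}, every row sum and column sum of $\Phi_0$ is zero.

Next we evaluate \eqref{jacquet} on $\phi\in V$. For $|x|>1$ we have $\phi\bigl(\sm0{-1}1x\bigr)=\chi_\fq(x)|x|^{-4}\phi(\infty)$. Hence the integral in \eqref{jacquet} equals
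\[\begin{cases}0&\text{if }\ord_\fq a\le-2,\\ q^{-1}\sum_{x\in k}\phi(x)\psi_\fq(-ax)&\text{if }\ord_\fq a=-1,\\ q^{-1}\sum_{x\in k}\phi(x)+B(a)\phi(\infty)&\text{if }\ord_\fq a\ge0,\end{cases}\]
with $B(a)\in\Z[1/q]$. So $\omega(\xi)=0$ for $\xi\notin\OO_\fq$. For any $\xi$, the number $\omega(\xi)$ is a linear combination of the values of $\Phi$ with coefficients in $\overline{\Z}[1/q]$, and to compute it mod $2$ we may replace $\Phi$ by $\Phi_0$.

If $\xi$ reduces to $0$ or $1$, the result is $0=\kappa(\xi)$, because the row and column sums of $\Phi_0$ and its values at $\infty$ vanish. For the other $\xi\in\OO_\fq$, put $d=y-x$ and $e=y/d$, so that $\xi x+(1-\xi)y=d(e-\xi)$. The result is then
\[q^{-8}\sum_{e\in k}\kappa(e)\sum_{d\in k^\times}\psi_\fq\bigl(-d(e-\xi)/\varpi\bigr)=q^{-7}\kappa(\xi).\]
Since $q$ is odd, this proves the lemma.
\end{proof}

\subsection{The global form}
For $v\in S$, choose $\phi_v,\phi'_v\in I_v$ so that $W_{\phi_v}$ and $W_{\phi'_v}$ are the characteristic functions of $U_v$ and $1-U_v$. Write $\phi_S,\phi_S'$ for their tensor products over $S$, and $\phi^\circ$ for the spherical vector away from $S'=S\cup\{\fq\}$. With $\Phi$ as in Lemma \ref{local}, set
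\[h=\sum_iE(\phi_S\otimes\phi_i\otimes\phi^\circ)\,E(\phi'_S\otimes\phi'_i\otimes\phi^\circ)\in M_8.\]
This form has trivial central character and is spherical outside $S'$. Under $\GL_2(\OO_\fq)$ it generates a sum of copies of $\tau_\theta$ and $\tau_{\theta^2}$. Its average over each $\GL_2(\OO_\fq)$-conjugate of $\sm1{\OO_\fq}01$ is therefore zero. By the Iwasawa decomposition, its constant terms vanish and $h$ is a cusp form. Write $h=\sum_{\pi\in\Pi}h_\pi$, where $\Pi$ is a finite set of cuspidal representations and $0\ne h_\pi\in\pi$.

For an integral ideal $\fn$ prime to $S'$, let $A(\fn)$ be the value of $W_h$ at an idele which is $1$ at $S$, is $\varpi^{-1}$ at $\fq$, and generates $\fn$ elsewhere. If $\lambda_\pi(\fn)$ is the eigenvalue of $T_\fn$ on $\pi$, there are constants $c_\pi$, independent of $\fn$, with
\begin{equation}\label{spectral}
A(\fn)=\sum_{\pi\in\Pi}c_\pi\lambda_\pi(\fn).
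\end{equation}
Neither $U_v$ nor $1-U_v$ contains $1$, so \eqref{product} applies. After rescaling $h$, it gives the finite sum
\begin{equation}\label{geometric}
A(\fn)=\sum_{\substack{\xi\in F\cap U\\0\ll\xi\ll1}}\omega(\xi)\prod_{\fl\notin S'}s_\fl(\xi,\ord_\fl\fn),
\end{equation}
where
\[s_\fl(\xi,e)=\sigma_\fl(e+\ord_\fl\xi)\,\sigma_\fl(e+\ord_\fl(1-\xi)).\]
From now on we fix an isomorphism $\C\simeq\overline{\Q}_2$.

\begin{lem}\label{half}
Every $A(\fn)/2$ lies in $\overline{\Z}_2$, and $A(\fn_0)/2$ is a unit.
\end{lem}
\begin{proof}
If $\ord_\fl(\xi(1-\xi))$ is odd, then $s_\fl(\xi,e)$ is even for every $e$ by \eqref{parity}. Condition (U1) supplies such a prime for each $\xi$. It is not $\fq$, because $\fq$ splits in $L$ and so $\eta(\fq)=1$. This proves the first claim.

By (U2) and Lemma \ref{local}, only $\xi_0$ contributes to $A(\fn_0)$. The factor $\omega(\xi_0)\equiv\kappa(\xi_0)$ is a unit, and the factor at $\fp_0$ is $2\bmod4$ by \eqref{two}. At every other $\fl\notin S'$, both arguments of $\sigma_\fl$ are even and nonnegative, so the factor is odd.
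\end{proof}

Each $\pi\in\Pi$ contains $\tau_\theta$ or $\tau_{\theta^2}$ at $\fq$, so $\pi_\fq$ is supercuspidal of depth zero. By Carayol \cite{Carayol}, there is a continuous representation $\rho_\pi:G_F\to\GL_2(\overline{\Q}_2)$, unramified at the finite primes outside $S'$, such that $\Frob_\fl$ has characteristic polynomial $Y^2-\lambda_\pi(\fl)Y+\Nm\fl^7$ for $\fl\notin S'$. Moreover $\rho_\pi$ is compatible with the local Langlands correspondence at $\fq$. Thus inertia at $\fq$ acts by $\vartheta\oplus\vartheta^{-1}$ for a tame character $\vartheta$ of order $r$, and Frobenius exchanges the two summands. Let $\overline\rho_\pi:G_F\to\SL_2(\overline{\F}_2)$ be the semisimplified reduction.

\begin{lem}\label{image}
For every $\pi\in\Pi$, the image of $\overline\rho_\pi$ is conjugate to $\SL_2(\F_Q)$ with $Q>(m+1)^2$.
\end{lem}
\begin{proof}
As $r$ is odd, $\vartheta$ and $\vartheta^{-1}$ remain distinct mod $2$. So $\overline\rho_\pi$ is irreducible on the decomposition group at $\fq$. By Dickson's classification, its image is either dihedral of twice odd order or conjugate to some $\SL_2(\F_Q)$.

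In the dihedral case, consider the quadratic extension cut out by the cyclic subgroup of index $2$. It is unramified at $\fq$, where inertia has odd order, so it lies in $L$. Then $\fq$ splits in it and the decomposition group has cyclic image, contradicting irreducibility. So the image is $\SL_2(\F_Q)$. Its order is divisible by $r$, which gives $Q\ge r-1>(m+1)^2$.
\end{proof}

\section{Denominators that are $m$th powers}\label{proof}
We now prove Theorem \ref{approx}. Let $\OO$ be the ring of integers of a finite extension of $\Q_2$ containing all the $c_\pi$ and $\lambda_\pi(\fn)$. Let $H\subseteq\prod_{\pi\in\Pi}\OO$ be the $\OO$-span of the elements $T_\fn=(\lambda_\pi(\fn))_\pi$. It is the $\OO$-algebra generated by the $T_\fl$ with $\fl\notin S'$. By \eqref{spectral} and Lemma \ref{half}, there is a surjective $\OO$-linear map
\[\Lambda:H\to\OO,\qquad\Lambda(T_\fn)=A(\fn)/2.\]

By Chebotarev, the continuous function $t(g)=(\Tr\rho_\pi(g))_\pi$ takes values in $H$. Every $\det\rho_\pi$ is the seventh power of the cyclotomic character, which is $1\bmod2$. Hence the image of $t$ in $R=H\otimes_\OO\overline{\F}_2$ satisfies \eqref{trace}. Since $\prod_\pi\OO$ is finite over $H$, every point of $R$ comes from some $\pi\in\Pi$. By Lemmas \ref{image} and \ref{powers}, $R$ is spanned by products of elements $t(g^m)$.

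It follows that $\Lambda$ takes a unit value on some product $t(g_1^m)\cdots t(g_n^m)$, possibly empty. By continuity and Chebotarev, we may take $g_i=\Frob_{\fl_i}$ for distinct primes $\fl_i\notin S'$. Now
\[t(\Frob_\fl^m)=T_{\fl^m}-\Nm\fl^7\,T_{\fl^{m-2}}.\]
Expanding the product and using \eqref{geometric}, we find that
\[\frac12\sum_{\substack{\xi\in F\cap U\\0\ll\xi\ll1}}\omega(\xi)\prod_{\fl\notin S'}w_\fl(\xi)\]
is a unit, where the integers $w_\fl(\xi)$ are given by
\[w_\fl(\xi)=\begin{cases}s_\fl(\xi,m)-\Nm\fl^7s_\fl(\xi,m-2)&\text{if }\fl\in\{\fl_1,\dots,\fl_n\},\\ s_\fl(\xi,0)&\text{otherwise.}\end{cases}\]

We claim that $w_\fl(\xi)$ is even in each of the following cases:
\begin{enumerate}[(i),noitemsep]
\item $\ord_\fl(\xi(1-\xi))$ is odd;
\item $\ord_\fl\xi=-j$ with $j>0$ and $j\ne m$.
\end{enumerate}
In case (i), every $s_\fl(\xi,e)$ is even. In case (ii) we have $s_\fl(\xi,e)=\sigma_\fl(e-j)^2$, so $s_\fl(\xi,0)=0$. Also $\sigma_\fl(m-j)$ and $\sigma_\fl(m-2-j)$ have the same parity by \eqref{parity}, since $j\ne m$. This proves the claim. Note that no prime is in both cases, because in case (ii) the valuation of $\xi(1-\xi)$ is $-2j$.

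By (U1), every $\xi$ in the sum has a prime $\fp\notin S'$ in case (i). So every term is integral after division by $2$, and some term is a unit. For the corresponding $\xi$, the number $\omega(\xi)$ is a unit and $w_\fl(\xi)$ is odd for all $\fl\ne\fp$. Hence $\fp$ is the only prime outside $S'$ in case (i), and no prime outside $S'$ is in case (ii). Finally, Lemma \ref{local} shows that $\xi$ is integral at $\fq$ with $\kappa(\xi)\ne0$. By \eqref{kappa}, both $\xi$ and $1-\xi$ are units at $\fq$. So $\xi$ satisfies (a), (b) and (c).\qed

\section{Applications}\label{applications}
\subsection{Dihedral extensions}
\begin{proof}[Proof of Theorem \ref{mainthm}]
Enlarge $S$ to contain the primes dividing $2m$, with $\varphi_v$ trivial at the new primes. Add one more prime at which $\varphi_v$ is unramified and sends Frobenius to a rotation of order $m$.

We use the standard generic dihedral cover (compare \cite{HM}). Let $\zeta$ be a primitive $m$th root of unity. Then $P=F(\zeta)$ is a plane over $F$, on which $D_m$ acts linearly by multiplication by $\mu_m$ and by complex conjugation. As $m$ is odd, the action on the line $\PP(P)$ is faithful. With $w=z/\overline z$, the function $s=w^m+w^{-m}$ on $\PP(P)$ is defined over $F$, is invariant, and has degree $2m$. So it is a $D_m$-cover of $\PP^1_F$, branched only over $\pm2$ and $\infty$. Its quotient by $\mu_m$ is obtained by adjoining $\sqrt{\delta(s^2-4)}$, where $\delta=(\zeta-\zeta^{-1})^2$. The fiber over any $s\ne\pm2$ in a field $F'\supseteq F$ defines a homomorphism $G_{F'}\to D_m$ up to conjugacy.

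For $v\in S$, the twist of $P\otimes_FF_v$ by $\varphi_v$ is again a plane over $F_v$, by Hilbert's Theorem 90. So the twisted cover has an $F_v$-point away from the ramification locus, and the fiber of the original cover over its image defines $\varphi_v$. By Krasner's lemma, there is a nonempty open set $U_v$ such that the fiber over $4\xi-2$ defines $\varphi_v$ for all $\xi\in U_v$.

Take $\xi$ and $\fp$ from Theorem \ref{approx}, and let $\varphi$ be defined by the fiber over $s=4\xi-2$. It has the required behavior on $S$. At each real place we have $-2<s<2$, so all points of the fiber have $|w|=1$ and are real. Hence $\varphi$ is trivial at the real places.

Write $s=u+u^{-1}$. The fiber splits over $F(\zeta,u^{1/m})$. By (c), the valuations of $u$ away from $S$ are divisible by $m$, so this field is unramified over $F(u)$ at the finite primes away from $S$. By (b), the only finite prime outside $S$ which ramifies in $F(u)=F(\sqrt{\xi^2-\xi})$ is $\fp$. So $\varphi$ is unramified outside $S\cup\{\fp\}$, and its inertia at $\fp$ has order at most $2$. This inertia contains a reflection, because $\delta(s^2-4)$ has odd valuation at $\fp$. The image also contains a rotation of order $m$, so $\varphi$ is surjective.
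\end{proof}

For Corollary \ref{cors}(1), take $m=3$ and $S=\varnothing$. For $\fp\nmid2$, inertia at $\fp$ is tame and generated by a transposition, so the cubic extension defined by $\varphi$ has discriminant $\fp$.

\subsection{Class groups of CM fields}
\begin{proof}[Proof of Corollary \ref{cors}(2)]
We control the order of the class by a congruence, following Yamamoto \cite{Yam}. Let $S$ consist of the primes above $2$ and an odd prime $v_0$ with $\Nm v_0\equiv1\bmod m$. For $v\in S$ choose a unit $u_v\ne\pm1$ of $F_v$, such that $u_{v_0}$ generates the multiplicative group of the residue field. Let $U_v$ be a small neighborhood of $(u_v+2+u_v^{-1})/4$.

Take $\xi$ and $\fp$ from Theorem \ref{approx}, write $4\xi-2=u+u^{-1}$, and put $K=F(u)$. This is a CM extension of discriminant $\fp$. Each $v\in S$ splits in it, with $u$ close to $u_v^{\pm1}$. So $(u)=\fa^m$ for a fractional ideal $\fa$.

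Suppose that $\fa^{m/\ell}=(\beta)$ for a prime $\ell\mid m$. Then $u=\epsilon\beta^\ell$ with $\epsilon$ a unit, and
\[u^2=u/\overline u=(\epsilon/\overline\epsilon)(\beta/\overline\beta)^\ell.\]
Here $\epsilon/\overline\epsilon$ is a root of unity in $K$, so it is $\pm1$ once we discard finitely many $\fp$. Then $u^2$ is an $\ell$th power in $K$, contrary to the choice of $u_{v_0}$. Therefore the class of $\fa$ has order $m$.
\end{proof}

\subsection{Minimal ramification}
\begin{proof}[Proof of Corollary \ref{cors}(3)]
Let $F$ be totally real of degree $d$, and let $G\subseteq S_d$ be the group of its Galois closure. Choose two rational primes which split completely in $F$. Apply Theorem \ref{mainthm} with $m=3$ and unramified conditions above these two primes. We ask that Frobenius be a transposition at one place above the first prime, a $3$-cycle at one place above the second, and trivial at the other places above them.

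The resulting totally real field of degree $3d$ has at most one more ramified rational prime than $F$. The group of its Galois closure is a subgroup of $S_3\wr G$ which maps onto $G$. It contains a transposition and a $3$-cycle, each supported in a single factor of $S_3^d$. Since $G$ is transitive, it contains every factor, so it equals $S_3\wr G$.

Starting from $\Q$ and repeating this $n$ times, we realize the $n$-fold wreath product with at most $n$ ramified primes. The group has a quotient $(\Z/2)^n$, and a real multiquadratic field of degree $2^n$ has at least $n$ ramified primes.
\end{proof}

\subsection{The index for $N\equiv1\bmod4$}
\begin{proof}[Proof of Corollary \ref{cors}(4)]
Apply Theorem \ref{mainthm} with $F=\Q$ and $D_3=\SL_2(\F_2)$. We take $\varphi$ trivial at $2$. At each of the given odd primes we take it unramified, with Frobenius of order $1$ or $3$ according as the prescribed eigenvalue is $0$ or $1$. Let $N$ be the ramified prime. The quadratic subfield is real and ramified only at $N$, so $N\equiv1\bmod4$.

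The representation $\varphi:G_\Q\to\SL_2(\F_2)$ is dihedral, has conductor $N$, and is unramified at $2$. Wiese \cite[Theorem 1]{Wiese} proved that such a representation comes from a Katz cuspidal eigenform of weight $1$, level $N$ and trivial character. So $c>0$, and $[\T:\T^{\an}]=2^c>1$ by Taylor's theorem.
\end{proof}

Over $\Q$, the hypothesis on $\cos(2\pi/m)$ allows only $m=3$. So our method does not show that the index is large.

\begin{ques}
Does Theorem \ref{mainthm} hold without the hypothesis $\cos(2\pi/m)\in F$? For $F=\Q$, this would show that $[\T:\T^{\an}]$ is unbounded as $N$ runs over the primes congruent to $1\bmod4$.
\end{ques}

\end{document}
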